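\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\diag{{\rm diag}}
\def\Kl{{\rm Kl}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\g{\mathfrak{g}}
\def\M{\mathfrak{M}}
\def\bv{\mathbf{v}}
\def\bz{\mathbf{z}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sump}{\sideset{}{^+}\sum}
\newcommand{\sumpm}{\sideset{}{^\pm}\sum}

\begin{document}

\title{Simultaneous Non-vanishing of Twists of $L$-functions of Degree Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet twists of two arbitrary unitary cuspidal representations $\pi$ and $\pi'$ of $\GL_3$ over $\Q$. We show that $L(\frac12,\pi\otimes\chi)$ and $L(\frac12,\pi'\otimes\chi)$ are both nonzero for at least $Q^{1-\eps}$ primitive characters $\chi$ of conductor at most $Q$, once $Q$ is large. We also obtain an asymptotic formula for the second moment of $L(\frac12,\pi\otimes\chi)$, with no average along the critical line.
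\end{abstract}

\maketitle

\section{Introduction}

It is expected that any finite collection of automorphic $L$-functions can be twisted by a single Dirichlet character so that none of the central values vanishes. For one cusp form this is a theorem of Rohrlich \cite{rohrlich} on $\GL_2$, of Luo \cite{luo} on $\GL_3$ (see also Blomer-Li \cite{BL}), and of Radziwi{\l}{\l}-Yang \cite{RY} on $\GL_4$. Two forms on $\GL_2$ are treated in \cite{BFKMMS}. Recently, Li-Li-Lin \cite{LLL} and Ghosh-Mitra \cite{GM} paired a cusp form for $\SL_3(\Z)$ with a Dirichlet $L$-function, and the preprint \cite{mixed} deals with three $L$-functions of degrees $3$, $2$ and $1$. In these works only one factor has degree three. Our main theorem settles the case of two cusp forms on $\GL_3$, and it covers the smaller partners at the same time.

\begin{thm}\label{thm:main}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_3(\A_\Q)$. Let $\sigma_1,\dots,\sigma_h$ be unitary cuspidal automorphic representations of $\GL_{d_1}(\A_\Q),\dots,\GL_{d_h}(\A_\Q)$ with $d_1+\dots+d_h\le3$. Then, for every $\eps>0$,
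\[
\#\Big\{\chi \text{ primitive of conductor}\le Q\,:\,L\big(\tfrac12,\pi\otimes\chi\big)\prod_{j=1}^hL\big(\tfrac12,\sigma_j\otimes\chi\big)\ne0\Big\}\gg Q^{1-\eps},\qquad\text{as }Q\to\infty.
\]
If $d_j\le2$ for all $j$, the lower bound improves to $Q^{2-\eps}$.
\end{thm}

The conductors, central characters and archimedean components are arbitrary, and the Ramanujan conjecture is not assumed. The same estimates give the second moment.

\begin{thm}\label{thm:second}
Let $\pi$ be as above, of conductor $D$, and let $\Psi$ be a smooth function supported in $[1,2]$. There is a constant $c_\pi>0$ such that
\[
\sum_{(q,D)=1}\Psi\Big(\frac qQ\Big)\sums_{\chi\bmod q}\big|L\big(\tfrac12,\pi\otimes\chi\big)\big|^2=c_\pi Q^2\log Q\int_1^2x\Psi(x)\,dx+O(Q^2\log\log Q),
\]
where the inner sum runs over primitive characters.
\end{thm}

This is a cuspidal analogue of the sixth moment of Dirichlet $L$-functions. Conrey, Iwaniec and Soundararajan \cite{CIS} evaluated that moment with an additional average along the critical line, which was removed by Chandee, Li, Matom\"aki and Radziwi{\l}{\l} \cite{CLMR}. For cuspidal $\pi$, Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} obtained a mean value theorem with a power saving, using an average of length at least $Q^\eps$ along the line.

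Both theorems come from a mixed moment of two $L$-functions of degree three. At the central point, such a moment contains unbalanced terms in which one variable has size $Q^2$ and the other has size $Q$. Here the divisor switching of \cite{CIS} no longer lowers the modulus. In \cite{CLMR} these terms are handled by factoring the coefficients, which is not possible for a cusp form. We use instead the Rankin-Selberg unfolding method on $\GL_3$ together with Bessel's inequality, a combination applied to moments by Blomer \cite{blomer}. The new point (Lemma~\ref{lem:unfold}) is to let the test vector vary with the point of integration. This bounds the mean square of $\sum\lambda_\pi(n)U(n/N)e(nx)$ even when the weight $U$ depends on the pattern of Farey fractions around $x$. The outcome is an asymptotic large sieve that reaches beyond the length $Q^2$ (Lemma~\ref{lem:offdiag}). The description of Farey fractions by lattices is well known (see Marklof \cite{marklof}), and the short unipotent average followed by mixing is in the spirit of Venkatesh \cite{venkatesh}. The remaining terms carry a root number. For these we use Luo's idea \cite{luo} of factoring the modulus, after merging two variables as in \cite{LLL}.

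Because of this last step, we save a power of $Q$ only when the moduli have a prime factor of suitable size (Proposition~\ref{prop:main}). We obtain neither a power saving in Theorem~\ref{thm:second} nor a positive proportion in Theorem~\ref{thm:main}.

\section{Notations and Preliminaries}\label{sec:background}

We write $e(x)=e^{2\pi ix}$, and $\widetilde\Psi(s)=\int_0^\infty\Psi(x)x^{s-1}dx$. The superscripts $*$, $+$ and $-$ on a sum over characters restrict it to primitive, even primitive and odd primitive characters. On a sum over residues, $*$ restricts to reduced classes. The number of primitive characters modulo $q$ is $\varphi^*(q)$. We put $\tau(\chi,n)=\sum_{a\bmod q}\chi(a)e(an/q)$ and $\tau(\chi)=\tau(\chi,1)$. The $\ell^2$-norm of a sequence is $\|a\|$, while $\|U\|_J$ is the largest supremum of a derivative of $U$ of order at most $J$. On a quotient $\Gamma\backslash G$, derivatives are taken along a fixed basis of left invariant vector fields. Implied constants may depend on $\eps$ and on the representations.

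Throughout, $\pi_1$ is a unitary cuspidal representation of $\GL_3(\A_\Q)$, and $\pi_2$ is an isobaric sum of unitary cuspidal representations of total degree three. Let $D_i$ be the conductor of $\pi_i$, let $\lambda_i(n)$ be the coefficients of $L(s,\pi_i)$, and let $\alpha_i(p)$ be the largest modulus of a local parameter at $p$. By \cite{LRS,MS}, we have $\alpha_i(p)\le p^{2/5}$, and the archimedean factor $\gamma_i(s)$ of $L(s,\pi_i\otimes\chi)$ is holomorphic for $\Re(s)>2/5$. This factor depends on $\chi$ only through its parity. For $p\nmid D_i$, the three parameters are permuted by $\alpha\mapsto1/\overline\alpha$, so that $\alpha_i(p)\le1+|\lambda_i(p)|$. Rankin-Selberg theory therefore gives
\begin{equation}\label{eqn:RS}
\sum_{n\le x}|\lambda_1(n)|^2\ll x\qquad\text{and}\qquad\sum_p\frac{\alpha_i(p)^2}{p^{\sigma}}\ll\log\frac1{\sigma-1}\quad(1<\sigma\le\tfrac32).
\end{equation}
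Comparing with an Euler product at $\sigma=1+1/\log x$, we find a constant $B\ge1$ such that
\begin{equation}\label{eqn:divisor}
\sum_{n\le x}\frac{d(n)|\lambda_i(n)|^2}{n}\ll(\log x)^B\qquad(x\ge 10),
\end{equation}
where $d(n)$ is the divisor function.

If $\pi_1\cong\pi_2\otimes|\det|^{it_0}$ for some real $t_0\neq0$, put $G(s)=e^{s^2}(1+s^2/t_0^2)$. Otherwise put $G(s)=e^{s^2}$. For a primitive character $\chi$ of conductor $q>1$ coprime to $D_1D_2$, define
\begin{equation}\label{eqn:V}
A_i(X)=\sum_{n\ge1}\frac{\lambda_i(n)\chi(n)}{\sqrt n}V_i\Big(\frac nX\Big),\qquad V_i(x)=\frac1{2\pi i}\int_{(2)}x^{-s}G(s)\frac{\gamma_i(1/2+s)}{\gamma_i(1/2)}\frac{ds}s.
\end{equation}
The function $V_i$ decays rapidly and $V_i(x)=1+O(x^{1/20})$. With $C_i=D_iq^3$, the approximate functional equation \cite[Theorem~5.3]{IK} states that, for every $X>0$,
\begin{equation}\label{eqn:afe}
L_i:=L\big(\tfrac12,\pi_i\otimes\chi\big)=A_i(X)+w_i\overline{A_i(C_i/X)},\qquad w_i=w_i^{\pm}\,\omega_i(q)q^{it_i}\,\chi(D_i)\frac{\tau(\chi)^3}{q^{3/2}}.
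\end{equation}
Here $w_i^\pm$ has modulus one and depends only on $\pi_i$ and the parity of $\chi$. The Dirichlet character $\omega_i$ modulo $D_i$ and the real number $t_i$ are determined by the central character. Note that $L_i=w_i\overline{L_i}$.

For a unitary cuspidal $\sigma$ of degree $d\le3$ and a positive integer $j$, the approximate functional equation and the large sieve \cite[Theorem~7.13]{IK} give the familiar bound
\begin{equation}\label{eqn:moments}
\sum_{q\le Q}\ \sums_{\chi\bmod q}\big|L\big(\tfrac12+it,\sigma\otimes\chi\big)\big|^{2j}\ll \big(Q(1+|t|)\big)^\eps\Big(Q^2+\big(Q(1+|t|)\big)^{dj/2}\Big),
\end{equation}
where $q$ is coprime to the conductor of $\sigma$.

We next recall some facts on the forms in $\pi_1$. Let $\Gamma$ be the group of matrices in $\SL_3(\Z)$ with last row congruent to $(0,0,1)$ modulo $D_1$. Let $W$ be a smooth vector in the Whittaker model of $\pi_{1,\infty}$. We denote by $\phi_W$ the restriction to $\GL_3(\R)$ of the cusp form whose Whittaker function is $W$ times the normalized newvectors at the finite places. It is left $\Gamma$-invariant, and $|\phi_W|$ is invariant under the center. For $h\in\GL_2(\R)$, a column $\bv\in\R^2$ and a row $\xi\in\Z^2$, put
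\[
W(h)=W\begin{pmatrix}h&0\\0&1\end{pmatrix},\quad\phi_W(h,\bv)=\phi_W\begin{pmatrix}h&\bv\\0&1\end{pmatrix},\quad\widehat\phi_W(h;\xi)=\int_{[0,1]^2}\phi_W(h,\bv)e(-\xi\bv)\,d\bv.
\]
Then $\widehat\phi_W(\gamma h;\xi)=\widehat\phi_W(h;\xi\gamma)$ for $\gamma\in\SL_2(\Z)$. The newvector at $p$ takes the value $\lambda_1(p^j)p^{-j}$ at $\diag(p^j,1,1)$ for $j\geq0$, and vanishes there for $j<0$ (see \cite{matringe} for ramified $p$). Hence, with $e_2=(0,1)$,
\begin{equation}\label{eqn:fourier}
\widehat\phi_W(h;e_2)=\sum_{n\ne0}\frac{\lambda_1(|n|)}{|n|}W\big(\diag(n,1)h\big).
\end{equation}
Let $N_2$ be the group of matrices ${\rm n}(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with $x\in\R$.

\begin{prop}\label{prop:kirillov}{\rm (Jacquet-Shalika \cite{JS}, Baruch \cite{baruch}, Jacquet \cite{jacquet}).}
The integral of $|\phi_W|^2$ over $\Gamma\backslash\SL_3(\R)$ is a fixed positive multiple of $\int_{N_2\backslash\GL_2(\R)}|W(h)|^2dh$. Moreover, let $W_0$ be a smooth function on $\GL_2(\R)$, compactly supported modulo $N_2$, with $W_0({\rm n}(x)h)=e(x)W_0(h)$. Then $W_0$ is the restriction of a unique smooth vector $W$.
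\end{prop}

If the support of $W_0$ is confined to a fixed compact set modulo $N_2$, the map $W_0\mapsto W$ is continuous by the closed graph theorem. Since cusp forms are bounded in terms of their Sobolev norms, each $\|\phi_W\|_j$ is then bounded in terms of finitely many derivatives of $W_0$.

Finally, we need the equidistribution of expanding horospheres. We recall the usual proof (see \cite[Section~2.4]{KM}).

\begin{prop}\label{prop:horosphere}
Let ${\rm u}(\bv)=\left(\begin{smallmatrix}1_2&\bv\\0&1\end{smallmatrix}\right)$ and $z_N=\diag(N^{-1/6},N^{-1/6},N^{1/3})$. There are $c>0$ and $j$ such that, for $N\ge1$ and every smooth $\Phi$ on $\Gamma\backslash\SL_3(\R)$ with mean value $\Phi_0$,
\[
\int_{[0,1]^2}\Phi({\rm u}(\bv)z_N)\,d\bv=\Phi_0+O(N^{-c}\|\Phi\|_j).
\]
\end{prop}

\begin{proof}
Replace the indicator of $[0,1]^2$ by a smooth compactly supported function whose integer translates sum to one. Conjugation $p\mapsto z_N^{-1}pz_N$ does not expand the block lower triangular subgroup. So we may replace ${\rm u}(\bv)$ by ${\rm u}(\bv)p$ and average smoothly over $p$ in a $\Delta$-neighborhood of the identity in that subgroup, at a cost $O(\Delta\|\Phi\|_1)$. The result is the inner product of $\Phi(\,\cdot\,z_N)$ with a probability density whose Sobolev norms are $\Delta^{-O(1)}$. We apply exponential mixing and take $\Delta$ to be a small negative power of $N$.
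\end{proof}

\section{Proof of the main theorem}

Theorem~\ref{thm:main} rests on an asymptotic formula for a twisted mixed moment. Fix an integer $D$ divisible by $D_1D_2$. Let $\T$ be the torus of tuples $\bz=(z_p)_{p|D}$ with $|z_p|=1$, equipped with its probability measure. For a rational number $x=\prod_{p|D}p^{x_p}$, write $\bz^x=\prod_{p|D}z_p^{x_p}$. Put
\[
P_{i,p}(z)=\Big(\sum_{j\ge0}\frac{\lambda_i(p^j)}{p^{j/2}}z^j\Big)^{-1},\qquad F(\bz)=\prod_{p|D}\Big(P_{1,p}(z_p)\overline{P_{2,p}(z_p)}\Big)^{-1}.
\]
Each $P_{i,p}$ is a polynomial with no zero in the closed unit disc.

\begin{prop}\label{prop:main}
Suppose that $\pi_1\not\cong\pi_2$ and that $D$ is divisible by all primes up to a sufficiently large bound. Put $w=w_1^+\overline{w_2^+}$ and $t=t_1-t_2$. There are $c\in\C^\times$ and $\delta>0$ with the following property. Fix $x$ as above, $\eps>0$, and a smooth complex-valued $\Psi$ supported in $[1,2]$. If $r$ is a prime with $Q^\eps\le r\le Q^{\delta/3}$, then
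\begin{multline*}
\sum_{\substack{q\equiv1\bmod D\\ r\| q}}\Psi\Big(\frac qQ\Big)\sump_{\chi\bmod q}\chi(x)L\big(\tfrac12,\pi_1\otimes\chi\big)\overline{L\big(\tfrac12,\pi_2\otimes\chi\big)}\\
=\frac{Q^2}r\int_\T\Big(\widetilde\Psi(2)\,cF(\bz)+wQ^{it}\widetilde\Psi(2+it)\,\bz^{D_1/D_2}\,\overline{cF(\bz)}\Big)\bz^x\,d\bz+O\Big(\frac{Q^2}{r^{6/5}}\Big).
\end{multline*}
\end{prop}

\begin{proof}
See Section~\ref{sec:mixed}.
\end{proof}

We now deduce Theorem~\ref{thm:main}. Take $\pi_1=\pi$, and let $\pi_2$ be the isobaric sum of the $\sigma_j$ and of enough trivial characters to reach degree three. If $\pi_2\cong\pi_1$, replace $\pi_2$ by $1\boxplus1\boxplus1$. By strong multiplicity one \cite{JS}, there is a prime $p_0\nmid D_1D_2$ with $P_{1,p_0}\ne P_{2,p_0}$. We take $D$ divisible by $p_0$.

The two main terms could cancel, and the twist $\chi(x)$ serves to prevent this (an extra twist plays the same role in \cite{mixed}). If $t\ne0$, choose $\Psi$ with $\widetilde\Psi(2)=1$ and $\widetilde\Psi(2+it)=0$, and choose $x$ with $\int_\T F(\bz)\bz^xd\bz\ne0$. If $t=0$, choose $\Psi$ with $\widetilde\Psi(2)=1$, and suppose that the integral in the proposition vanishes for every $x$. Then $cF+w\bz^{D_1/D_2}\overline{cF}$ is identically zero. Varying only $z_{p_0}$, we see that $P_{2,p_0}/P_{1,p_0}$ maps the unit circle into a line through the origin. This function is holomorphic on the closed disc, so it is constant, and its value at $0$ is $1$. This contradicts the choice of $p_0$.

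In both cases we have found $x$ and $\Psi$ for which the integral is a nonzero constant. Taking $r\asymp Q^\eps$, we obtain
\[
Q^{2-\eps}\ll\sum_{\substack{q\le2Q\\(q,D)=1}}\ \sums_{\chi\bmod q}|L_1L_2|.
\]
Let $\mathcal N$ be the number of nonzero terms on the right. If $\pi_2$ is cuspidal, H\"older's inequality with exponents $2,4,4$ and \eqref{eqn:moments} give $Q^{2-\eps}\ll\mathcal N^{1/2}Q^{3/2+\eps}$. If $\pi_2$ is not cuspidal, we use the exponent $2$ for $L_1$ and the exponent $8/d$ for each constituent of $\pi_2$ of degree $d$. This gives $Q^{2-\eps}\ll\mathcal N^{1/8}Q^{7/4+\eps}$. Theorem~\ref{thm:main} follows.

\section{Mixed Moment}\label{sec:mixed}

In this section we reduce Proposition~\ref{prop:main} to two lemmas, which are proved in Sections~\ref{sec:offdiag} and~\ref{sec:dual}. In both of them $u$ and $v$ are fixed nonzero integers.

\begin{lemma}\label{lem:offdiag}
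There are $0<\delta\le\eta\le1/40$ and $J$, depending only on $\pi_1$, with the following property. Let $\Psi$ and $V$ be smooth and supported in $[1,2]$ and $[1/2,2]$ respectively. Let $\theta(q)$ be bounded by one, of period at most $Q^\delta$, and supported on integers coprime to $uvD_1$. Suppose that $M,N\ge1$ satisfy
\[
{\rm(a)}\quad M,N\le Q^{2-\eta/2}\qquad\text{or}\qquad{\rm(b)}\quad M\le Q^{7/4},\ \ N\le Q^{2+4\eta}.
\]
Put $b_n=\lambda_1(n)n^{-1/2}V(n/N)$. Then, for arbitrary complex numbers $(a_m)_{1\le m\le M}$,
\[
\sum_q\theta(q)\Psi\Big(\frac qQ\Big)\sums_{\chi\bmod q}\ \sum_{un\ne vm}b_n\overline{a_m}\,\chi(un)\overline\chi(vm)\ll Q^{2-\delta}\|a\|\,\|\Psi\|_J\|V\|_J.
\]
\end{lemma}

\begin{lemma}\label{lem:dual}
Let $r\le Q$ be a prime not dividing $uv$. For arbitrary complex numbers $(c_\ell)_{1\le\ell\le(Q/r)^2}$,
\[
\sum_{\substack{q\le2Q\\ r\|q}}\Big|\sums_{\chi\bmod q}\frac{\tau(\chi)^3}{q^{3/2}}\sum_\ell c_\ell\,\chi(u)\overline\chi(v\ell)\Big|\ll Q^2r^{-5/4}\|c\|.
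\]
\end{lemma}

Write $x=u/v$ in lowest terms. Let $y=Q^{1-3\eta}$ and $z=Q^{1+\eta}$. For use in Section~\ref{sec:second}, the discussion up to and including \eqref{eqn:Z} also allows $\pi_2=\pi_1$, in which case we take $z=y$ instead. Put $A^\flat=A_2(C_2/z)-A_2(z)$. By \eqref{eqn:afe},
\[
L_2=A_2(z)+A^\flat+w_2\overline{A_2(z)},\qquad\text{whence}\qquad A^\flat=w_2\overline{A^\flat}.
\]
Multiply the conjugate of the first identity by $L_1=w_1\overline{L_1}$. Expand $L_1$ by \eqref{eqn:afe}, with $X=\sqrt{C_1}$ in the middle term and $X=C_1/y$ in the other two. This gives
\begin{equation}\label{eqn:split}
L_1\overline{L_2}=(S+S')+w_1\overline{w_2}\,\overline{(S+S')},
\end{equation}
where
\[
S=A_1(C_1/y)\overline{A_2(z)}+A_1\big(\sqrt{C_1}\big)\overline{A^\flat}\qquad\text{and}\qquad S'=w_1\overline{A_1(y)A_2(z)}.
\]
Each $A_i(X)$ may be cut off at $XQ^{\eta/3}$ with a negligible error. We detect parity by $\frac12(1\pm\chi(-1))$, so the lemmas are applied with both signs of $u$.

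After truncation, $A_1(y)A_2(z)$ is a Dirichlet polynomial of length at most $Q^{2-\eta}$. Its coefficients do not depend on $q$, and have norm $O((\log Q)^B)$ by \eqref{eqn:divisor}. So for primes $r\le Q^{\eta/2}$ not dividing $D$, Lemma~\ref{lem:dual} gives
\begin{equation}\label{eqn:Sprime}
\sum_{\substack{Q\le q\le2Q\\(q,D)=1,\ r\|q}}\Big|\sumpm_{\chi\bmod q}\chi(x)S'\Big|\ll Q^2r^{-5/4}(\log Q)^B.
\end{equation}

We turn to $S$. Let $n$ and $m$ be the variables of $A_1$ and $A_2$. We insert a smooth dyadic partition in $n$, and separate $q$ from $m$ and $n$ by the integral \eqref{eqn:V} on the line $\Re(s)=1/\log Q$. The resulting weights have norms growing polynomially in $|s|$, which the decay of $G$ absorbs. The first term of $S$ then falls under case (b) of Lemma~\ref{lem:offdiag}, and the second under case (a). When $\pi_2=\pi_1$ and $z=y$, the second term falls under case (b) with the roles of $m$ and $n$ exchanged. Thus only the diagonal $n=vk$, $m=uk$ survives. Its weight differs from $V_1(n/\sqrt{C_1})$ by
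\[
\Big(V_1\Big(\frac{ny}{C_1}\Big)-V_1\Big(\frac n{\sqrt{C_1}}\Big)\Big)\overline{V_2\Big(\frac mz\Big)}+V_1\Big(\frac n{\sqrt{C_1}}\Big)\Big(\overline{V_2\Big(\frac{mz}{C_2}\Big)}-1\Big)\ll Q^{-1/50}\Big(1+\frac k{Q^{3/2}}\Big)^{-2}.
\]
Hence, for $\theta$ as in Lemma~\ref{lem:offdiag} and supported on integers coprime to $D$,
\begin{multline}\label{eqn:S}
\sum_q\theta(q)\Psi\Big(\frac qQ\Big)\sumpm_{\chi\bmod q}\chi(x)S\\
=\frac12\sum_{k\ge1}\frac{\lambda_1(vk)\overline{\lambda_2(uk)}}{k\sqrt{uv}}\sum_{(q,k)=1}\theta(q)\varphi^*(q)\Psi\Big(\frac qQ\Big)V_1\Big(\frac{vk}{\sqrt{D_1q^3}}\Big)+O(Q^{2-\delta/2}).
\end{multline}

Put $\g(\ell)=\prod_{p|\ell}(1-p^{-1})(1-p^{-2})^{-2}$. Since $\varphi^*={\rm id}*\mu*\mu$, for $(b,D)=1$ and $\Phi$ supported in $[1,2]$ we have
\begin{equation}\label{eqn:count}
\sum_{\substack{q\equiv b\bmod D\\(q,\ell)=1}}\varphi^*(q)\Phi\Big(\frac qX\Big)=\frac{\g(D\ell)}{\zeta(2)^2\varphi(D)}\widetilde\Phi(2)X^2+O\big(X^{1+\eps}\ell^\eps\|\Phi\|_1\big).
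\end{equation}
We are thus led to the series
\[
Z(s)=\sum_{k\ge1}\frac{\lambda_1(vk)\overline{\lambda_2(uk)}}{k^s\sqrt{uv}}\g(Dk)=\g(D)\prod_pZ_p(s).
\]
Let $\Re(s)\ge19/20$. Each $Z_p(s)$ converges absolutely there. For $p\nmid D$, we have $Z_p(s)=1+\g(p)\sum_{j\ge1}\lambda_1(p^j)\overline{\lambda_2(p^j)}p^{-js}$. Writing $\alpha=\alpha_1(p)\alpha_2(p)\le p^{4/5}$, we get
\[
Z_p(s)L_p(s,\pi_1\times\widetilde\pi_2)^{-1}=1+O\big(\alpha p^{-39/20}+\alpha^2p^{-19/10}\big)=1+O\big(\alpha p^{-11/10}\big).
\]
By \eqref{eqn:RS}, the product $H(s)$ of these factors over $p\nmid D$ converges absolutely and is bounded. Therefore
\begin{equation}\label{eqn:Z}
Z(s)=\g(D)H(s)L^D(s,\pi_1\times\widetilde\pi_2)\prod_{p|D}Z_p(s)\qquad(\Re(s)\ge19/20),
\end{equation}
where $L^D$ omits the Euler factors at $p|D$.

Now assume the hypotheses of Proposition~\ref{prop:main}. Then $H(1)\ne0$, because $D$ is divisible by all small primes. The value $L^D(1,\pi_1\times\widetilde\pi_2)$ is finite, and it is nonzero by Shahidi \cite{shahidi}. Expanding $F$ shows that $\prod_{p|D}Z_p(1)=\int_\T F(\bz)\bz^xd\bz$. Moreover, $G(s)Z(1+s)$ is holomorphic for $\Re(s)\ge-1/20$, by our choice of $G$.

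Let $\theta$ be the indicator of the conditions $q\equiv1\bmod D$ and $r\|q$. For $q=rq'$ we have $\varphi^*(q)=(r-2)\varphi^*(q')$. Only $k$ with $r\nmid k$ occur in \eqref{eqn:S}, and for these we apply \eqref{eqn:count} to $q'$ with $\ell=rk$. The condition $r\nmid k$ removes the Euler factor $Z_r(s)=1+O(r^{4/5-\Re(s)})$. We insert \eqref{eqn:V} and shift the contour to $\Re(s)=-1/20$, crossing only the pole at $s=0$. Together with \eqref{eqn:Sprime}, this yields
\[
\sum_q\theta(q)\Psi\Big(\frac qQ\Big)\sump_{\chi\bmod q}\chi(x)(S+S')=\frac{Q^2}r\widetilde\Psi(2)\int_\T cF(\bz)\bz^x\,d\bz+O\Big(\frac{Q^2}{r^{6/5}}\Big),
\]
where
\[
c=\frac{\g(D)H(1)L^D(1,\pi_1\times\widetilde\pi_2)}{2\zeta(2)^2\varphi(D)}\neq0.
\]
On our family, $w_1\overline{w_2}=wq^{it}\chi(D_1/D_2)$. So the second half of \eqref{eqn:split} is evaluated by conjugating the same formula, with $x$ replaced by $D_2/(xD_1)$ and $\Psi(\xi)$ by $\overline{\Psi(\xi)}\xi^{-it}$. This proves Proposition~\ref{prop:main}.

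\section{Proof of Lemma~\ref{lem:offdiag}}\label{sec:offdiag}

We write $\lambda=\lambda_1$ and normalize so that $\|\Psi\|_J,\|V\|_J\le1$. We first prove a mean square estimate by unfolding, then apply it to Farey fractions, and finally pass to primitive characters.

\subsection*{Unfolding}
Let $\Gamma(R)\subset\SL_2(\Z)$ be the principal congruence subgroup of level $R$. Give $X_R=\Gamma(R)\backslash\SL_2(\R)$ the quotient of a fixed Haar measure, so that its volume is $O(R^3)$. Put
\[
g_{x,N}={\rm n}(x)\diag(N^{-1/2},N^{1/2}),\qquad\text{so that}\qquad(q,-a)g_{x,N}=\Big(\frac q{\sqrt N},\,(qx-a)\sqrt N\Big).
\]

\begin{lemma}\label{lem:unfold}
There are $0<\delta_0\le1/2$ and $J\ge4$ such that, for all $N,R\ge1$ and every smooth function $U$ on $X_R\times\R$ supported in $X_R\times[1/2,2]$,
\[
\int_0^R\Big|\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}U\Big(g_{x,N},\frac nN\Big)e(nx)\Big|^2dx\ll\int_{X_R}\int_{1/2}^2|U(g,y)|^2dy\,dg+R^3N^{-\delta_0}\|U\|_J^2.
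\]
\end{lemma}

\begin{proof}
Let $B^-$ be the lower triangular subgroup of $\SL_2(\R)$, with right Haar measure $db$. Fix a nonzero smooth function $\beta$ on $B^-$ supported near the identity. The products ${\rm n}(x)\diag(y,1)b$, with $y\neq0$ and $b\in B^-$, parametrize an open subset of $\GL_2(\R)$. For each $g\in X_R$, Proposition~\ref{prop:kirillov} provides a vector $W_g$ whose restriction to $\GL_2(\R)$ is supported in this subset and satisfies
\[
W_g\big({\rm n}(x)\diag(y,1)b\big)=e(x)\,|y|^{1/2}\,U(gb^{-1},y)\,\beta(b).
\]
Write $\phi_g=\phi_{W_g}$, and let $\mathcal F(x)$ be the sum over $n$ in the lemma. If $g=g_{x,N}b$, then $N^{-1/2}g={\rm n}(x)\diag(1/N,1)b$, and \eqref{eqn:fourier} gives
\[
\widehat\phi_g(N^{-1/2}g;e_2)=N^{-1/2}\beta(b)\mathcal F(x).
\]
In these coordinates the Haar measure is a fixed multiple of $N\,dx\,db$. The stabilizer of $e_2$ in $\Gamma(R)$ is $\Gamma_\infty={\rm n}(R\Z)$, and $\phi_{\gamma g}=\phi_g$ for $\gamma\in\Gamma(R)$. Folding the integral and applying Bessel's inequality, we obtain
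\begin{align}
\int_0^R|\mathcal F(x)|^2dx&\ll\int_{\Gamma_\infty\backslash\SL_2(\R)}\big|\widehat\phi_g(N^{-1/2}g;e_2)\big|^2dg=\int_{X_R}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma(R)}\big|\widehat\phi_g(N^{-1/2}g;e_2\gamma)\big|^2dg\nonumber\\
&\le\int_{X_R}\int_{[0,1]^2}\big|\phi_g(N^{-1/2}g,\bv)\big|^2d\bv\,dg.\label{eqn:bessel}
\end{align}

Fix $g$, and let $g_0\in\SL_2(\Z)g$ lie in the standard Siegel set. The inner integral in \eqref{eqn:bessel} does not change if the argument $N^{-1/2}g$ is replaced by $N^{-1/2}g_0$, the form $\phi_g$ being kept fixed. It is then the integral in Proposition~\ref{prop:horosphere} for $\Phi=|\phi_g(\,\cdot\,\diag(g_0,1))|^2$. For $J$ large enough, the remark after Proposition~\ref{prop:kirillov} gives $\|\Phi\|_0\ll\|U\|_J^2$ and $\|\Phi\|_j\ll\|g_0\|^{2j}\|U\|_J^2$. The same proposition bounds the mean value of $\Phi$. So the inner integral is
\[
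\ll\int_{B^-}\int_{1/2}^2|U(gb^{-1},y)|^2|\beta(b)|^2dy\,db+\min\big(1,\|g_0\|^{2j}N^{-c}\big)\|U\|_J^2.
\]
We integrate over $g\in X_R$. In the first term we use the right invariance of the measure. In the second we use that $\|g_0\|>N^{c/4j}$ only on a set of measure $O(R^3N^{-c/2j})$. The lemma follows.
\end{proof}

From now on we fix
\[
\eta=\frac{\delta_0}{40J},\qquad\delta_1=\frac{\eta\delta_0}{120},\qquad\delta=\frac{\delta_1}{50},\qquad P=Q^{2-\eta/3},
\]
and put $f(x)=\sum_nb_ne(nx)$. By \eqref{eqn:RS}, we have $\|b\|\ll1$.

\subsection*{Farey fractions}
Let $R\le Q^{\delta_1}$ be a positive integer, and let $\vartheta$ be a function on $(\Z/R\Z)^2$ bounded by one. Consider the measure
\[
\nu=Q^{-2}\sum_q\Psi\Big(\frac qQ\Big)\sum_{\substack{a\in\Z\\(a,q)=1}}\vartheta(q,a)\,\delta_{a/q}
\]
on $\R$, where $\delta_{a/q}$ is a unit point mass. It has period $R$. We put $\nu_0=R^{-1}\nu([0,R))$.

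\begin{lemma}\label{lem:farey}
Suppose that $M,N\le P$, or that $M\le Q^{9/5}$ and $N\le Q^{2+4\eta}$. Let $A(x)=\sum a_\xi e(\xi x)$, where $\xi$ runs over the elements of $R^{-1}\Z$ with $|\xi|\le M$. Then
\[
\mathcal E:=\frac1R\int_{[0,R)}f(x)\overline{A(x)}\,\big(d\nu(x)-\nu_0\,dx\big)\ll Q^{-\delta_1}\|a\|.
\]
\end{lemma}

\begin{proof}
Fix a real even Schwartz function $\kappa$ whose Fourier transform equals one on $[-3,3]$, and put $\kappa_X(x)=X\kappa(Xx)$.

\smallskip
\emph{Case 1: $M,N\le P$.} The frequencies of $f\overline A$ are at most $3P$ in size. So we may replace $d\nu$ by $\rho(x)dx$, where $\rho=\nu*\kappa_P$. The fractions in $\nu$ are $(4Q^2)^{-1}$-spaced, whence $\rho\ll1$. Put $T=Q/\sqrt P$ and $Y=T^{1/10}=Q^{\eta/60}$. Then
\[
\rho(x)=T^{-2}\sum_{(a,q)=1}\vartheta(q,a)\,\Omega\big(T^{-1}(q,-a)g_{x,P}\big),\qquad\Omega(s_1,s_2)=\Psi(s_1)\kappa(s_2/s_1).
\]
Both $\Omega$ and its gradient are $O((1+|s|)^{-3})$. Let $\M$ be the set of $x$ for which the unimodular lattice $\Z^2g_{x,P}$ has a nonzero vector shorter than $1/Y$.

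Suppose that $x\notin\M$. Then the lattice has a fundamental cell of diameter $O(Y)$, and it has $O(L^2Y^2)$ nonzero points of length at most $L$, for every $L>0$. Remove the condition $(a,q)=1$ by M\"obius inversion over $d|(a,q)$. The terms $d>\sqrt T$ contribute $O(\sum_{d>\sqrt T}Y^2d^{-2})=O(Y^{-3})$. For $d\le\sqrt T$, split $(q/d,a/d)$ into classes modulo $R$. Each class gives a Riemann sum for $\int\Omega$ with cells of diameter $O(dRY/T)$. So this $d$ contributes $\mu(d)d^{-2}(\vartheta_d\int\Omega+O(dRY/T))$, where $\vartheta_d$ is the mean of $\vartheta(d\,\cdot\,)$. As $R\le Y$, we conclude that $\rho$ is within $O(Y^{-3})$ of a bounded constant outside $\M$.

The set $\M$ is covered by the arcs
\[
\Big|x-\frac aq\Big|\le\frac1{qY\sqrt P},\qquad q\le\frac{\sqrt P}Y,\quad(a,q)=1,
\]
whose measure modulo one is at most $2Y^{-2}$. Since $\nu_0$ is the mean of $\rho$, it follows that $\rho=\nu_0+O(Y^{-2})$ outside $\M$. By the Cauchy-Schwarz inequality,
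\[
|\mathcal E|^2\ll\|a\|^2\Big(Y^{-4}+\int_{\M\cap[0,1]}|f(x)|^2dx\Big).
\]

By the additive large sieve \cite[Theorem~7.7]{IK}, the arcs with $C<q\le2C$ contribute $O((C^2+N)/(CY\sqrt P))$ to the last integral. Summing dyadically, those with $q>\sqrt{N/Y}$ contribute $O(Y^{-1/2})$. The other arcs exist only if $N\ge Y$, and on them $\Z^2g_{x,N}$ has a nonzero vector of length at most $2Y^{-1/2}$. Choose a function $\omega$ on $X_1$ that equals one on all such lattices, is supported on a set of measure $O(1/Y)$, and has $\|\omega\|_J\ll1$. One obtains $\omega$ by convolving the indicator of a slightly larger neighborhood of the cusp with a fixed bump function. By Lemma~\ref{lem:unfold} at level one with $U(g,y)=\omega(g)V(y)$, these arcs contribute $O(Y^{-1}+Y^{-\delta_0})$. Hence $\mathcal E\ll Y^{-\delta_0/2}\|a\|=Q^{-\delta_1}\|a\|$.

\smallskip
\emph{Case 2: $M\le Q^{9/5}$ and $P<N\le Q^{2+4\eta}$.} Here $f$ and $A$ have no common frequency, so the term with $\nu_0$ vanishes. Put $T=Q/\sqrt N$ and $K=Q^{5\eta}$. Then $KT^2\ge Q^\eta$ and $N/K\ge M$. Thus $A=A*\kappa_{N/K}$, and
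\begin{equation}\label{eqn:cauchy}
|\mathcal E|^2=\Big|\frac1R\int_0^R\overline{A(x)}\,\big((f\nu)*\kappa_{N/K}\big)(x)\,dx\Big|^2\le\frac{\|a\|^2}R\int_0^R\big|\big((f\nu)*\kappa_{N/K}\big)(x)\big|^2dx.
\end{equation}
For $g\in\SL_2(\R)$, write $(s_1,s_2)=(q,-a)g$ and $\varsigma=s_2/s_1$, and define
\[
\Theta(g,y)=\frac1{KT^2}\sum_{\substack{(q,a)\in\Z^2\\ \text{primitive}}}\vartheta(q,a)\,\Psi\Big(\frac{s_1}T\Big)\kappa\Big(\frac\varsigma K\Big)e(-y\varsigma).
\]
This function is left $\Gamma(R)$-invariant. At $g=g_{x,N}$ we have $s_1/T=q/Q$ and $\varsigma=N(x-a/q)$. Writing $e(na/q)=e(nx)e(-\varsigma n/N)$, we find
\[
\big((f\nu)*\kappa_{N/K}\big)(x)=\sum_n\frac{\lambda(n)}{\sqrt n}U\Big(g_{x,N},\frac nN\Big)e(nx),\qquad U(g,y)=V(y)\Theta(g,y).
\]

For every $g$, the slopes $\varsigma$ of distinct primitive vectors with $T\le s_1\le2T$ differ by at least $(4T^2)^{-1}$, because the determinant of two such vectors is a nonzero integer. In particular $\sum(1+|\varsigma|/K)^{-2}\ll KT^2$. The mean value theorem for well-spaced exponentials now gives, uniformly in $g$,
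\[
\int_{1/2}^2|\Theta(g,y)|^2dy\ll(1+T^2)\frac{KT^2}{(KT^2)^2}\ll Q^{-\eta}.
\]
Under a left invariant vector field, the derivatives of $\log s_1$ and of $\varsigma$ are polynomials in $\varsigma$ of degree at most two. Hence every derivative of order at most $J$ of a summand of $\Theta$ is $O(K^{2J}(1+|\varsigma|/K)^{-2})$ for $y\in[1/2,2]$, and $\|U\|_J\ll K^{2J}$. By \eqref{eqn:cauchy} and Lemma~\ref{lem:unfold},
\[
|\mathcal E|^2\ll R^2\big(Q^{-\eta}+Q^{20J\eta-\delta_0}\big)\|a\|^2\ll Q^{-2\delta_1}\|a\|^2.\qedhere
\]
\end{proof}

\subsection*{Primitive characters}
We may assume $u>0$. For an arbitrary character $\chi$ modulo $q$, induced by $\chi^*$ of conductor $q^*$, put $k=q/q^*$ and
\[
\mathcal B(\chi)=\sum_nb_n\tau(\overline\chi,un),\qquad\mathcal A(\chi)=\sum_ma_m\tau(\overline\chi,vm).
\]
Let $\mathcal O(\chi)$ be the part of $\mathcal B(\chi)\overline{\mathcal A(\chi)}$ with $un\ne vm$. The sum in Lemma~\ref{lem:offdiag} equals
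\[
\sum_q\frac{\theta(q)\Psi(q/Q)}{\varphi(q)}\sum_{\chi\bmod q}\Big(\sum_{h|q}\frac{\mu(h)}h\Big)\Big(\sum_{c|k}\mu(c)\Big)\mathcal O(\chi).
\]
We restrict to $c,h\le E:=Q^{\delta_1/4}$. This changes the product of the two brackets by $O(Q^\eps/E)$ if $k=1$, not at all if $1<k\le E$, and by $O(Q^\eps)$ if $k>E$.

To bound the effect of this change, we use the formula \cite[Lemma~3.1.3]{miyake}
\begin{equation}\label{eqn:gauss}
\tau(\overline\chi,n)=\tau(\overline{\chi^*})\sum_{d|(n,k)}d\,\mu(k/d)\,\overline{\chi^*}(k/d)\,\chi^*(n/d).
\end{equation}
The series $\sum_n\lambda(dn)\chi^*(n)n^{-s}$ is $L(s,\pi_1\otimes\chi^*)$ times a finite Euler product, which is holomorphic and $O(d^{2/5+\eps})$ for $\Re(s)\ge1/2$. By Mellin inversion,
\[
\mathcal B(\chi)\ll Q^\eps\sqrt{q^*}\,k^{9/10}\int_\R\big|L\big(\tfrac12+it,\pi_1\otimes\chi^*\big)\big|\frac{dt}{(1+|t|)^4}.
\]
So by \eqref{eqn:moments}, the sum of $|\mathcal B(\chi)|^2/\varphi(q)$ over the pairs $(q,\chi)$ with a given $k$ is $O(Q^{2+\eps}k^{-6/5})$. On the other hand, with $A_0(x)=\sum_ma_me(mx)$, the large sieve gives
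\[
\sum_{\substack{q\le2Q\\(q,v)=1}}\frac1{\varphi(q)}\sum_{\chi\bmod q}|\mathcal A(\chi)|^2\le\sum_{q\le2Q}\ \sums_{a\bmod q}|A_0(a/q)|^2\ll Q^2\|a\|^2.
\]
By the Cauchy-Schwarz inequality, the restriction changes the sum of $\mathcal B\overline{\mathcal A}$ by $O(Q^{2+\eps}E^{-1/10}\|a\|)$. For the terms with $un=vm$, \eqref{eqn:gauss} gives $|\tau(\overline\chi,un)|^2\ll Q^\eps q^*(n,k)^2$. Their sum therefore changes by
\[
\ll Q^{2+\eps}\sum_{un=vm}|b_na_m|\Big(\frac1E+\sum_{k>E}\frac{(n,k)^2}{k^3}\Big)\ll Q^{2+2\eps}E^{-1}\|a\|.
\]
Both errors are $O(Q^{2-\delta}\|a\|)$.

It remains to treat fixed $c,h\le E$ dividing $q$. We have $c|k$ exactly when $\chi$ is trivial on the group of units $1+jq/c$ modulo $q$. Here $j$ runs over the classes modulo $c$ with $(1+jq/c,c)=1$. Let $\vartheta_l(q,a)$ be the proportion of these $j$ with $aj\equiv l\bmod c$. It depends only on $a$ modulo $c$ and on $q$ modulo $c^2$. Orthogonality gives
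\[
\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ c|k}}\mathcal B(\chi)\overline{\mathcal A(\chi)}=\sum_{l\bmod c}\ \sums_{a\bmod q}\vartheta_l(q,a)\,f\Big(\frac{ua}q\Big)\overline{A_0\Big(\frac{va}q+\frac{vl}c\Big)},
\]
and this identity holds term by term in $m$ and $n$. For each $l$, we apply Lemma~\ref{lem:farey} with
\[
A(x)=A_0\Big(\frac{vx}u+\frac{vl}c\Big),\qquad\vartheta(q,a')=\begin{cases}\theta(q)\vartheta_l(q,a'/u)&\text{if }c|q,\ h|q,\ u|a',\\0&\text{otherwise.}\end{cases}
\]
We take $R$ to be $uc^2h$ times the period of $\theta$. For large $Q$ we have $R\le Q^{\delta_1}$, and conditions (a) and (b) place $|v|M/u$ and $N$ in the range of that lemma. Now $f$, $A$ and $\nu$ all have period $u$, so the sum over $q$ and $a$ equals $uQ^2R^{-1}\int_{[0,R)}f\overline A\,d\nu$. Its terms with $un=vm$ add up to $uQ^2\nu_0R^{-1}\int_0^Rf\overline A\,dx$. The remaining terms therefore give $uQ^2\mathcal E$. Summing over $c$, $h$ and $l$, we get $O(E^3Q^{2-\delta_1}\|a\|)$. This completes the proof of Lemma~\ref{lem:offdiag}.

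\section{Proof of Lemma~\ref{lem:dual}}\label{sec:dual}

Write $q=rd$ and $\chi=\psi\chi'$, with $\psi$ and $\chi'$ primitive modulo $r$ and $d$. Then $\tau(\chi)=\psi(d)\chi'(r)\tau(\psi)\tau(\chi')$. For $r\nmid a$, we have
\[
K(a):=\frac1{r^2}\sums_{\psi\bmod r}\tau(\psi)^3\overline\psi(a)=\Big(1-\frac1r\Big)\Kl_3(a)+\frac1{r^2},\qquad\Kl_3(a)=\frac1r\sum_{x_1x_2x_3\equiv a}e\Big(\frac{x_1+x_2+x_3}r\Big),
\]
and we put $K(a)=0$ for $r|a$. Deligne's bound gives $K\ll1$. We also use the estimate
\begin{equation}\label{eqn:BB}
\sum_{\ell\bmod r}K(b\ell)\overline{K(b'\ell)}\,e(j\ell/r)\ll r^{1/2}\qquad(r\nmid bb'j).
\end{equation}
For $\Kl_3$ in place of $K$, this goes back to Birch and Bombieri's appendix to \cite{FI} (see also \cite[Section~3]{FKM}), and \eqref{eqn:BB} follows at once.

Put $X=2Q/r$ and $b_d\equiv v\,\overline{ud^3}\bmod r$. The sum in the lemma is at most
\[
r^{1/2}\sum_{\substack{d\le X\\ r\nmid d}}\ \sums_{\chi'\bmod d}\Big|\sum_\ell c_\ell K(b_d\ell)\overline{\chi'}(\ell)\Big|\le r^{1/2}X\bigg(\sum_{\substack{d\le X\\ r\nmid d}}\ \sums_{a\bmod d}\Big|\sum_\ell c_\ell K(b_d\ell)e\Big(\frac{a\ell}d\Big)\Big|^2\bigg)^{1/2},
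\]
by the Cauchy-Schwarz inequality and the usual passage to additive characters. It suffices to show that the sum in parentheses is $O(r^{1/2}X^2\|c\|^2)$.

Choose a Schwartz function $\kappa\ge0$ with $\kappa\ge1$ on $[0,1]$ and Fourier transform supported in $[-1,1]$. By duality, it is enough to bound the row sums of the absolute values of the Hermitian matrix
\[
\Delta\Big(\frac ad,\frac{a'}{d'}\Big)=\sum_{\ell\in\Z}\kappa\Big(\frac\ell{X^2}\Big)K(b_d\ell)\overline{K(b_{d'}\ell)}\,e\Big(\ell\Big(\frac ad-\frac{a'}{d'}\Big)\Big).
\]
Expand $K(b_d\ell)\overline{K(b_{d'}\ell)}$ in the characters $e(j\ell/r)$. The coefficient is $O(1)$ for $j=0$, and $O(r^{-1/2})$ otherwise by \eqref{eqn:BB}. By Poisson summation, the remaining sum over $\ell$ is $O(X^2)$, and it vanishes unless $a'/d'$ is within $X^{-2}$ of $a/d+j/r$ modulo one. For given $a/d$ and $j$, there are $O(1)$ such fractions. Each row sum is therefore $O(X^2(1+r\cdot r^{-1/2}))$, as required.

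\section{Second Moment}\label{sec:second}

We finish by proving Theorem~\ref{thm:second}. In Section~\ref{sec:mixed}, take $\pi_1=\pi_2=\pi$, $D=D_1$, $x=1$ and $z=y$. Then \eqref{eqn:split} reads $|L_1|^2=2\Re(S+S')$. We may assume that $\Psi$ is real.

Let $\theta$ be the indicator of $(q,D)=1$. By \eqref{eqn:Z}, the series $Z(s)=\sum_k|\lambda_1(k)|^2\g(Dk)k^{-s}$ has a simple pole at $s=1$. Its residue $\varrho$ is positive, since every factor of $H(1)$ is positive. Shifting the contour in \eqref{eqn:V}, we get for $X\asymp Q^{3/2}$
\[
\sum_{k\geq1}\frac{|\lambda_1(k)|^2\g(Dk)}kV_1\Big(\frac kX\Big)=\frac32\varrho\log Q+O(1).
\]
We combine this with \eqref{eqn:S} and \eqref{eqn:count}, and sum over the reduced classes modulo $D$ and both parities. The result is
\[
\sum_{(q,D)=1}\Psi\Big(\frac qQ\Big)\sums_{\chi\bmod q}2\Re(S)=c_\pi\widetilde\Psi(2)Q^2\log Q+O(Q^2),\qquad c_\pi=\frac{3\varrho}{\zeta(2)^2}.
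\]

To estimate the contribution of $S'$, let $I=[(\log Q)^{4B},Q^{\eta/2}]$. By \eqref{eqn:Sprime}, the moduli exactly divisible by some prime $r\in I$ contribute
\[
\ll Q^2(\log Q)^B\sum_{r\in I}r^{-5/4}\ll Q^2.
\]
Any other modulus either has no prime factor in $I$ or is divisible by the square of one. An upper bound sieve shows that there are $O(Q\log\log Q/\log Q)$ such $q\le2Q$. For each of them $|S'|=|A_1(y)|^2$, and the truncated sum $A_1(y)$ is shorter than $q$. Orthogonality and \eqref{eqn:RS} then give
\[
\sums_{\chi\bmod q}|S'|\ll Q\log Q.
\]
These moduli therefore contribute $O(Q^2\log\log Q)$, and Theorem~\ref{thm:second} is proved.

\end{document}
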